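\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Sb}{\mathbf{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\qb}{\overline{\mathfrak{q}}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Fr}{\mathrm{Frob}}
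\newcommand{\ext}{\operatorname{ext}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{assu}[theo]{Assumption}
\numberwithin{equation}{section}

\title{Harder's Eisenstein extensions and Selmer groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pink's formula exhibits Tate classes in the boundary cohomology of the Shimura variety of a unitary group of signature $(n+1,1)$. Such a class is attached to an $n$-dimensional automorphic Galois representation $V$. When the root number of $V$ is $-1$ it defines an extension of the trivial representation by $V$, and Harder asked whether extensions of this kind are non-trivial. We prove that the extension is non-trivial as soon as the Bloch--Kato Selmer group of $V$ has dimension at most one. This holds for every even $n$ and for large $\ell$, under assumptions on the weights, the ramification and the image of $V$. In particular a Selmer group of dimension one is then spanned by the class of an algebraic cycle. The proof rests on an Ihara lemma for Eisenstein classes and on level raising at a prime of semistable reduction.
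\end{abstract}

\tableofcontents

\section{Introduction}

The theorem of Manin and Drinfeld splits the cohomology of an open modular curve into an interior part and a boundary part. Harder \cite{Har} observed that on a Shimura variety of higher dimension the same Hecke eigenvalues may occur in both parts when an $L$-function vanishes at its centre. He proposed the resulting extensions as a source of the mixed motives predicted by the conjectures of Beilinson and Bloch--Kato. Their graded pieces are well understood. In particular the boundary part is given by Pink's formula \cite{Pin92} and the theorems of Nomizu--van Est and Kostant (see \cite{Tai} for the $\ell$-adic Nomizu--van Est theorem in derived categories). These results do not say whether the extension splits; see \cite{BaCa} for this question on Picard surfaces.

In this article we consider an imaginary quadratic field $E$ and the $\ell$-adic representation $V$, of weight $-1$, attached to a conjugate self-dual cuspidal representation of $\GL_n(\A_E)$ with root number $-1$. The cohomology of a ball quotient of dimension $n+1$ contains an extension
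\begin{equation}\label{eq:intro}
0 \longrightarrow V \longrightarrow H_{\Qlb} \longrightarrow \Qlb \longrightarrow 0,
\end{equation}
whose class $\kappa \in H^1_f(E,V)$ comes from an algebraic cycle. Under Assumptions \ref{assu:Pi} and \ref{assu:ell}, and for large $\ell$, we prove in Theorem \ref{thm:main} that
\[ \dim H^1_f(E,V) \leq 1 \quad \Longrightarrow \quad \kappa \neq 0. \]
So a Selmer group of dimension one is spanned by an algebraic cycle, as the Bloch--Kato conjecture predicts. The even integer $n$ is arbitrary, and there is no ordinarity assumption.

For elliptic curves and Heegner points such an implication is the converse to the theorem of Gross--Zagier and Kolyvagin, proved by Skinner \cite{Ski} and W.~Zhang \cite{Zha}; see \cite{Wan} for Heegner cycles. In higher rank the results known to us are of three other kinds. One can show that a non-zero cycle class spans the Selmer group \cite{LTXZZ,Dis,Swe}. One can deduce that a cycle is non-zero from the derivative of a complex or $p$-adic $L$-function \cite{LL,Dis}. Finally one can construct Selmer classes by deforming automorphic forms \cite{BC,SU}, but these classes are not known to be algebraic. Already for $n=2$ our representations lie outside the range of Heegner cycles. In that case Castella and Do \cite{CD} construct a class from diagonal cycles and show that it spans the Selmer group if it is non-zero.

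The idea of the proof is as follows. We choose a split prime $q$ such that Frobenius has an eigenvalue on $V$ congruent to $q$ modulo a large power of $\ell$. We show that the whole of \eqref{eq:intro} is then congruent to cusp forms which are new at $q$. The Galois representation on these forms has two relevant off-diagonal entries. One goes from $V$ to the trivial character and is generated by the monodromy $\nu$ at $q$. The other goes in the opposite direction and is controlled by the Selmer group, so in rank one it is nearly generated by one element $b$. The Eisenstein ideal is thus nearly generated by $\nu b$. The geometry at $q$ shows that the cokernel of $\nu$ accounts for the whole Eisenstein congruence. By multiplicity one $b$ must be nearly surjective, and this says that $\kappa$ is not very divisible.

Two difficulties arise. First, the congruence requires an Ihara lemma for the Eisenstein class. We transfer the question to holomorphic forms by the crystalline comparison theorem, as Diamond and Taylor did for Shimura curves \cite{DT}, and then restrict these forms to a definite unitary group. Second, the Eisenstein congruence need not come from a single cusp form, which prevents a direct use of multiplicity one. We remedy this by adding one Taylor--Wiles variable. Our use of the monodromy operator goes back to Ribet \cite{Rib}, and our use of ramified classes to Kolyvagin and to \cite{BD}. Level raising for non-tempered forms on $\Un(3)$ was studied in \cite{BG}, and our analysis of the Eisenstein ideal is modelled on that of Bellaïche and Chenevier on eigenvarieties \cite{BC}.

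Section \ref{sec:ball} fixes the setting and states the known results that we use. Among them is the endoscopic classification for unitary groups, which in the literature still relies on the twisted weighted fundamental lemma. In Section \ref{sec:ext} we construct $\kappa$ and the cycle. Sections \ref{sec:old} and \ref{sec:aux} choose the auxiliary primes and prove the Ihara lemma. Section \ref{sec:nearby} treats the geometry at $q$, Section \ref{sec:ideal} the Eisenstein ideal and Section \ref{sec:patch} the patching argument. The theorem is proved in Section \ref{sec:main}.

\section{Ball quotients and their intersection cohomology}\label{sec:ball}

Let $G_E$ be the absolute Galois group of $E$, let $c$ be complex conjugation and let $\eps$ be the cyclotomic character. Frobenius elements are geometric. Fix an even integer $n \geq 2$ and put $N=n+2$ and $d=n+1$. Let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_E)$ with $\Pi^c \simeq \Pi^\vee$.

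\begin{assu}\label{assu:Pi}
\begin{enumerate}
\item The parameter of $\Pi_\infty$ is $\bigoplus_i (z/\overline z)^{a_i}$ with $a_i \in \frac12+\Z$ and $a_1 > \dots > a_n \geq 3/2$.
\item Let $\Sigma$ be the set of finite places of $E$, not split over $\Q$, where $\Pi$ is ramified. For $v \in \Sigma$ the representation $\Pi_v$ is the isobaric sum of an unramified twist of the Steinberg representation of $\GL_2$ and an unramified representation. We have $|\Sigma| \equiv n/2 \bmod 2$.
\item The root number $\epsilon(1/2,\Pi)$ is $-1$.
\end{enumerate}
\end{assu}

There is no condition at the split places. Given a prime $\ell$ and $\iota:\Qlb \simeq \mathbb{C}$, let $V$ be the representation of $G_E$ with $L(V,s)=L(s+1/2,\Pi)$. It is pure of weight $-1$ and satisfies $V^c \simeq V^\vee(1)$. The jumps of its Hodge filtration are all $\leq -2$ at one embedding of $E$ and all $\geq 1$ at the other.

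\begin{assu}\label{assu:ell}
The representation $V$ has a model over the ring of integers $\Oc_0$ of a finite extension of $\Q_\ell$ with the following properties.
\begin{enumerate}
\item The image of $G_E$ lies between $\SL_n(\Oc_0)$ and $\GL_n(\Oc_0)$, or between $\Sp_n(\Oc_0)$ and $\mathrm{GSp}_n(\Oc_0)$. We write $\Sb$ for $\SL_n$ or $\Sp_n$ accordingly.
\item The reduction $\Vb$ has the same conductor as $V$ at every place not dividing $\ell$.
\end{enumerate}
\end{assu}

Throughout, $\ell$ is larger than a bound depending only on $\Pi$ and on choices made independently of $\ell$. We fix a large enough finite extension $\Oc$ of $\Oc_0$, with uniformizer $\varpi$ and residue field $\F$, and a stable lattice $V_\Oc$.

By the parity condition there is a positive definite Hermitian space $W_0$ of dimension $n$ which is non-split exactly at the finite places in $\Sigma$. Let $W$ be the sum of $W_0$ and a hyperbolic plane, and let $\Gb=\Un(W)$. This group has $\Q$-rank one. We define a level $K=\prod_p K_p$ as follows.

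If $p$ splits, $K_p$ is the mirabolic congruence subgroup whose level is the conductor of $\Pi$ at a place above $p$. A generic representation with $K_p$-fixed vectors has at most this conductor, and in case of equality its fixed vectors form a line \cite{JPSS}.

If $p$ does not split, $K_p$ is a special parahoric subgroup of maximal volume. A tempered representation with $K_p$-fixed vectors is then the spherical constituent of a representation induced from a unitary character of the minimal Levi subgroup, trivial on its parahoric subgroup \cite{Mac,HR}. So its fixed vectors form a line and it is determined by its base change. This base change has the same conductor as $\Pi$, namely $1$ on $\Sigma$ and $0$ elsewhere.

Let $X=X_K$ be the Shimura variety of $\Gb$. It has dimension $d$ over $E$, and its minimal compactification $X^*$ is obtained by adding finitely many cusps. We treat $X$ as a quotient of a variety of neat level by a fixed finite group, of order prime to $\ell$. Over a fixed abelian extension $E_1$ of $E$ it is a union of components of a moduli space of pairs $(A_0,A)$, where $A_0$ is an elliptic curve with complex multiplication by $E$ and $A$ is an abelian variety \cite{RSZ}. We use the corresponding integral models.

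Let $\Vc$ be the local system attached to the infinitesimal character $(a_1,\dots,a_n,\frac12,-\frac12)$, with a Tate twist by $N/2$. Cohomology is taken over algebraic closures, so that $IH^d(X^*,\Vc)$ has weight $-1$. We use the following facts, at all levels.

\begin{enumerate}
\item[(A)] A cohomological discrete automorphic representation $\pi$ of $\Gb$, or of a definite unitary group, has an Arthur parameter, and Arthur's multiplicity formula holds \cite{Mok,KMSW,CZ}. The real packets are those of Adams and Johnson \cite{MR}. The cuspidal constituents of the parameter are tempered. The associated semisimple Galois representation $\rho_\pi$ satisfies local-global compatibility, has distinct Hodge--Tate weights, and is crystalline at $\ell$ if $\pi_\ell$ is unramified \cite{CH,Car}. For $\Gb$ we normalize it by $\rho_\pi^c \simeq \rho_\pi^\vee(1)$.
\item[(B)] The group $IH^i(X^*,\Vc)$ is $\bigoplus \pi_f^K \otimes \Wc^i(\pi_f)$, and is computed by the $(\mathfrak g,K_\infty)$-cohomology of the discrete spectrum \cite{Loo,SS}. The $N$ discrete series representations contribute one dimension each, in degree $d$ and in distinct Hodge degrees. These degrees are the Hodge--Tate weights of $\rho_\pi$, and they are the only possible jumps of the Hodge filtration on $H^d_{\mathrm{dR}}(X,\Vc)$.
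\item[(C)] For $g \in G_E$ the characteristic polynomial of $\rho_\pi(g)$ annihilates $g$ on $\Wc^d(\pi_f)$. This is the congruence relation \cite{Wed}, together with \cite{LS} and Chebotarev's theorem. Of the two conjugate Shimura data we choose the one for which it takes this form.
\end{enumerate}

\begin{lemm}\label{lem:ident}
Let $\rho$ and $\Wc$ be representations of $G_E$ of the same dimension $s$. Assume that the derived group of the connected algebraic monodromy group of $\rho$ is $\SL_s$ or $\Sp_s$, that $\Wc$ has distinct Hodge--Tate weights, and that the characteristic polynomial of $\rho(g)$ annihilates $\Wc(g)$ for all $g$. Then $\Wc \simeq \rho$.
\end{lemm}
\begin{proof}
Let $\Gamma$ be the algebraic monodromy group of $\Wc \oplus \rho$. By Sen's theorem a general element of $\Gamma^0$ has distinct eigenvalues on $\Wc$, hence the same characteristic polynomial on $\Wc$ and on $\rho$. Since $\rho$ is irreducible on $\Gamma^0$ we get $\Wc \simeq \rho \otimes \theta$ with $\theta$ of finite order. Each component of $\Gamma$ contains an element $g$ such that $\rho(g)$ has distinct eigenvalues and non-zero trace. For this element the two characteristic polynomials agree again, so $\theta(g)=1$.
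\end{proof}

\section{The Eisenstein extension}\label{sec:ext}

Let $\sigma$ be the automorphic representation of $\Un(W_0)$ with base change $\Pi$ which is spherical, at each non-split prime, for the parahoric subgroup cut out by $K_p$. Let $\Ic$ be the representation of $\Gb(\A_f)$ unitarily induced from $|\cdot|_E^{1/2} \otimes \sigma_f$, and let $\Jc$ be its Langlands quotient. Both $\Ic^K$ and $\Jc^K$ are lines. At a split prime this follows from \cite{JPSS} and $\Jc_p = 1_{\GL_2} \times \Pi_v$, and at the other primes from the Gindikin--Karpelevich formula.

Let $x$ be the system of Hecke eigenvalues of $\Jc$ at almost all split primes. Its Galois representation is $V \oplus 1 \oplus \eps$. We denote generalized eigenspaces by $[x]$.

\begin{prop}\label{pro:ext}
Let $K'$ be a level which agrees with $K$ at the non-split primes. With coefficients in $\Qlb$, the groups $H^i(X_{K'},\Vc)[x]$ and $H^i_c(X_{K'},\Vc)[x]$ vanish for $i \neq d$, and there is an exact sequence
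\[ 0 \longrightarrow \Jc^{K'} \otimes V \longrightarrow H^d(X_{K'},\Vc)[x] \longrightarrow \Ic^{K'} \longrightarrow 0, \]
where $G_E$ acts trivially on $\Ic^{K'}$.
\end{prop}
\begin{proof}
By \cite[Theorem 5.3.1]{Pin92} and Kostant's theorem, the boundary cohomology $H^i_\partial$ is a sum of representations induced from pairs $(\chi,\sigma')$, where $\chi$ is a Hecke character and $\sigma'$ is automorphic on $\Un(W_0)$. With a suitable normalization $G_E$ acts on such a summand by $\chi$, and the Hecke eigenvalues are those of $\rho_{\sigma'} \oplus \chi \oplus (\chi^c)^{-1}\eps$. They equal $x$ only if $\sigma'$ has base change $\Pi$ and $\chi \in \{1,\eps\}$, and the level forces $\sigma'=\sigma$. Thus $H^i_\partial[x]$ vanishes for $i \neq d-1,d$, and $H^d_\partial[x]=\Ic^{K'}$.

The Arthur parameter attached to $x$ is $\psi=\Pi \boxplus [2]$. Its component group is generated modulo the centre by $s_\psi$, and $\epsilon_\psi(s_\psi)=\epsilon(1/2,\Pi)=-1$. At a finite prime the packet contains $\Jc_p$, whose sign at $s_\psi$ is $+1$. At a split prime this is the only member. At a non-split prime it is the only member with $K_p$-fixed vectors, since all members have the same extended cuspidal support. The real packet consists of a non-tempered Langlands quotient, with sign $+1$, and of $n$ discrete series representations, with sign $-1$. So $IH^i[x]=0$ for $i \neq d$, and $IH^d[x]=\Jc^{K'}\otimes\Wc$ with $\dim \Wc=n$. By (C) and purity the characteristic polynomial of $V(g)$ annihilates $\Wc(g)$, and Lemma \ref{lem:ident} gives $\Wc \simeq V$.

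The proposition now follows from the exact sequences relating $IH$, $H$, $H_c$ and $H_\partial$ for isolated singularities. In degree $d$ the relevant one is $0 \to IH^d \to H^d \to H^d_\partial \to IH^{d+1}$.
\end{proof}

For $K'=K$ we obtain the extension \eqref{eq:intro} and its class $\kappa$. The extension is crystalline at $\ell$, and $H^1(E_v,V)=0$ for $v \nmid \ell$ by purity. Hence $\kappa \in H^1_f(E,V)$.

\begin{prop}\label{pro:cycle}
There are a smooth projective $E$-scheme $\overline{\mathcal A}$, an integer $s$, a projection of $H^{2s-1}(\overline{\mathcal A},\Qlb(s))$ onto a direct summand $V$, and a homologically trivial cycle of codimension $s$ with coefficients in $\Qlb$, whose Abel--Jacobi class projects to $\kappa$.
\end{prop}
\begin{proof}
By Shapiro's lemma we may work over $E_1$, and we may pass to a neat level. Up to a Tate twist $\Vc$ is a summand of the relative cohomology of $\mathcal A=A^i \times A_0^j \to X$ for some $i$ and $j$. Let $\overline{\mathcal A} \to X^*$ be a smooth projective toroidal compactification \cite{Pin90}, and let $\partial\mathcal A$ be the preimage of the cusps. The components of $\partial\mathcal A$ are toric bundles over abelian varieties isogenous to powers of $A_0$. Their cohomology is semisimple and satisfies the Tate conjecture.

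By the decomposition theorem a shift of $IC(\Vc)$ is a direct summand of the direct image of $\Qlb(s)$. The line $\Ic^K \subset H^d_\partial=H^{d+1}_{\mathrm{cusps}}(X^*,IC(\Vc))$ therefore gives a Galois invariant class in $H^{2s}_{\partial\mathcal A}(\overline{\mathcal A},\Qlb(s))$. This class lies in the part of lowest weight, which is a quotient of the cohomology of the components of $\partial\mathcal A$. So it is the class of a cycle supported on $\partial\mathcal A$. The cycle is homologically trivial because $IH^{d+1}[x]=0$. Its Abel--Jacobi class is given by the localization sequence, and the summand of this sequence attached to $IC(\Vc)$ and $x$ is \eqref{eq:intro}.
\end{proof}

Choose the embedding of $E$ at which the Hodge jumps of $V$ are negative. By (B) the last step of the Hodge filtration of $H^d_{\mathrm{dR}}(X,\Vc)$ is then $\mathrm{Fil}^0$. It is the space of holomorphic automorphic forms with values in a certain automorphic vector bundle $\omega$. By Proposition \ref{pro:ext} the space $\mathrm{Fil}^0[x]$ is a line mapping isomorphically to $\Ic^K$. We fix a generator $\Ec$ of this line, defined over $\overline\Q$.

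\section{Oldforms and restriction to a definite unitary group}\label{sec:old}

Let $q=\q\qb$ be a split prime not dividing the level. The integral model of $X$ at $\q$ carries a one-dimensional $q$-divisible group of height $N$. Using its Tate module we view vectors of level $K_q$ as functions of a lattice $L \subset \Q_q^N$. Exchanging $\q$ and $\qb$ replaces lattices by their duals. Let $T_i$ be the sum over the lattices between $L$ and $q^{-1}L$ which contain $L$ with index $q^i$. The Hecke polynomial
\[ P(Z)=\sum_{i=0}^N (-1)^i q^{i(i-1)/2}\,T_i\,Z^{N-i} \]
specializes to the characteristic polynomial of $q^{N/2}\Fr_\q$ on $\rho_\pi$.

Let $X_0(q)$ be the cover of $X$ classifying inclusions $L \subset L'$ of index $q$. Let $p_1$ and $p_2$ be the projections given by $L$ and $L'$. Let $U$ be the operator which sums over the pairs $L' \subset L''$ with $L''/L$ cyclic, and let $U^t$ be its transpose. The spherical Hecke algebra acts at this level through the Bernstein centre, and $P(U)=P(q^d/U^t)=0$. Passing to dual lattices exchanges $p_1$ with $p_2$ and $U$ with $U^t$.

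The following computation is a form of Reeder's description of oldforms \cite{Ree}. For a spherical vector $f$ and $1 \leq i \leq N$ define $f_i(L \subset L')=\sum f(\tilde L)$, summing over $L' \subset \tilde L \subset q^{-1}L$ with $[\tilde L:L]=q^i$. In particular $f_1=p_2^*f$.

\begin{lemm}\label{lem:old}
Let $f$ be a Hecke eigenvector over a $\Z[1/q]$-algebra, on which $P(Z)=\prod_j (Z-x_j)$. Put $S=\prod_{j \neq 1}(U-x_j)$. Then
\begin{align}
q^{-d}x_1\,Sp_1^*f = Sp_2^*f &= \sum_{i=0}^{N-1} (-1)^i q^{i(i-1)/2}x_1^{N-1-i}f_{i+1}, \label{eq:old1}\\
p_{1*}Sp_1^*f &= \prod_{j \neq 1}(qx_1-x_j)\,f. \label{eq:old2}
\end{align}
\end{lemm}
\begin{proof}
The first equality follows from $Up_1^*=q^dp_2^*$. A subspace of dimension $i$ of $q^{-1}L'/L'$ which is not contained in the hyperplane $q^{-1}L/L'$ has $q^{i-1}$ lines outside this hyperplane. Hence $Uf_i=q^{i-1}(T_if_1-f_{i+1})$. Put $w_i=q^{(i-1)(i-2)/2}f_i$ and let $c_i$ be the eigenvalue of $q^{i(i-1)/2}T_i$. Then $w_{i+1}=c_iw_1-Uw_i$, so that
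\[ (-1)^iw_{i+1}=(U^i-c_1U^{i-1}+\dots+(-1)^ic_i)\,w_1. \]
Multiplying by $x_1^{N-1-i}$ and summing gives $(P(U)-P(x_1))/(U-x_1)=S$ applied to $w_1$. This is \eqref{eq:old1}. We also have $p_{1*}f_i=\frac{q^i-1}{q-1}T_if$. So $p_{1*}$ sends the right-hand side of \eqref{eq:old1} to
\[ q^{-d}\,\frac{P(qx_1)-q^NP(x_1)}{q-1}\,f=q^{-d}x_1\prod_{j \neq 1}(qx_1-x_j)\,f. \qedhere \]
\end{proof}

Write $W=W' \perp W''$ with $W'$ positive definite of dimension $N-1$. The group $\Gb'=\Un(W')\times\Un(W'')$ fixes a point $z_0$ of the ball and defines a special subvariety $X_{\Gb'}$ of dimension zero. Sections of $\omega$ on $X_{\Gb'}$ are automorphic forms on $\Gb'$. For almost all $q$ the lattice $L$ decomposes according to $W' \perp W''$. We lift $X_{\Gb'}$ to $X_0(q)$ by multiplying the second summand by $q^{-1}$. Then \eqref{eq:old1} reads
\begin{equation}\label{eq:restr}
(Sp_2^*f)|_{X_{\Gb'}}=\langle q\rangle\,P_{\Gb'}(x_1)\,(f|_{X_{\Gb'}}),
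\end{equation}
where $P_{\Gb'}$ is the Hecke polynomial of $\GL_{N-1}$ and $\langle q\rangle$ is an invertible Hecke operator for $\Un(W'')$.

\begin{lemm}\label{lem:phi}
There are a split prime $r$, unramified in $E_1$ and for $\Pi$, a $\overline\Q$-linear combination $\Ec'$ of translates of $\Ec$, and a linear form $\varphi$ on the sections of $\omega$ on $X_{\Gb'}$ of a suitable level, with the following properties.
\begin{enumerate}
\item The form $\varphi$ is defined over $\overline\Q$, is a Hecke eigenvector at almost all split primes, and satisfies $\varphi(\Ec'|_{X_{\Gb'}}) \neq 0$.
\item Let $\rho_\varphi$ be the Galois representation whose Frobenius polynomials are the specializations of $P_{\Gb'}$ at $\varphi$. The image under $\rho_\varphi$ of an inertia group at $r$ is a group of scalars of order greater than $N$.
\end{enumerate}
\end{lemm}
\begin{proof}
Choose a large split prime $r$ and a character $\theta$ of $\Z_r^\times$ of order greater than $N$. The standard module $\Ic_r$ is generic and is generated by its spherical vector. It is therefore a quotient of the representation of $\GL_N(\Q_r)$ generated by $\Ec$, and this representation is generic too. By the theory of Bernstein and Zelevinsky its restriction to $\GL_{N-1}(\Q_r)$ contains the compact induction of a non-degenerate character of the unipotent radical. The latter contains a non-zero vector on which $\GL_{N-1}(\Z_r)$ acts by $\theta\circ\det$. We obtain a non-zero holomorphic form $\Ec''$ with this property, fixed by an open subgroup $K_r''$.

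Suppose that $\Ec''(z_0,g)=0$ for all $g \in \Gb(\A_f^r)$. The group $\Gb(\Q)\cap K_r''$ is dense in $\Gb(\mathbb R)$, so $\Ec''(z,g)=0$ for all $z$ and all such $g$. Since $\Gb(\Q)K_r''=\Gb(\Q_r)$ this forces $\Ec''=0$. Hence a translate $\Ec'$ of $\Ec''$ away from $r$ has non-zero restriction to $X_{\Gb'}$. We take $\varphi$ to factor through an irreducible automorphic representation in which this restriction has a non-zero component. At $r$ that representation is the twist of a spherical one by a character extending $\theta$, and (2) follows from (A).
\end{proof}

We fix $r$, $\Ec'$ and $\varphi$ before choosing $\ell$.

\section{Auxiliary primes and Ihara's lemma}\label{sec:aux}

From now on $\Vc$ has coefficients in $\Oc$, and $\m$ is the maximal ideal of the Hecke algebra given by $x$ modulo $\varpi$. The Betti cohomology of $X$ is finitely generated and carries finitely many systems of eigenvalues. So for large $\ell$ the complexes $R\Gamma(X,\Vc)_\m$ and $R\Gamma_c(X,\Vc)_\m$ are free modules concentrated in degree $d$. The module $H=H^d(X,\Vc)_\m$ is a lattice in \eqref{eq:intro}, and is an extension of $\Oc$ by $V_\Oc$.

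\begin{defi}\label{def:adm}
Let $\q$ be a place above a prime $q$ which splits completely in $E_1$ and divides neither $\ell$ nor the levels fixed so far. We call $\q$ admissible if the following hold.
\begin{enumerate}
\item The eigenvalues of $\Fr_\q$ on $V \oplus 1 \oplus \eps$ lie in $\Oc$ and are distinct modulo $\varpi$. One eigenvalue $\alpha$ on $V$ is congruent to $q$.
\item The only pairs of eigenvalues $(\beta,\beta')$ with $\beta \equiv q\beta' \bmod \varpi$ are $(\alpha,1)$ and $(1,q^{-1})$.
\item The number $q^{N/2}$ is not an eigenvalue of $\rho_\varphi(\Fr_\q)$ modulo $\varpi$.
\end{enumerate}
The precision of $\q$ is the valuation $k$ of $q-\alpha$. It is finite by purity.
\end{defi}

\begin{lemm}\label{lem:cheb}
There are admissible places of arbitrarily large precision. If $\xi \in H^1(E,\Vb(1))$ is non-zero and unramified at $r$, there is an admissible place at which $\xi$ is unramified and non-zero.
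\end{lemm}
\begin{proof}
The characters $\eps$ and $\eps^j\det V$, for $|j| \leq 2n$, come from fixed algebraic Hecke characters of infinite order. The orders of their reductions tend to infinity with $\ell$. So we can choose $g \in G_{E_1}$ such that, modulo $\varpi$, the element $q_0=\eps(g)^{-1}$ has large order and $\det V(g) \neq q_0^j$ for $|j| \leq 2n$.

The group $\Sb(\Oc_0)$ is perfect, so it lies in the image of the commutator subgroup of $G_E$. Multiplying $g$ by an element of this subgroup, we can make $V(g)$ equal to any diagonal matrix with the same determinant, or with the same multiplier if $\Sb=\Sp_n$. We take $q_0$ as first eigenvalue and choose the free eigenvalues generically. In the symplectic case the eigenvalue paired with $q_0$ is imposed, but it avoids $q_0^{-2},\dots,q_0^{2}$ by the condition on the determinant. Thus $g$ satisfies the analogues of (1) and (2), with $\alpha=q_0$ exactly.

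Now let $\xi$ be given, and let $E_2$ be the extension of $E_1$ cut out by $\Vb$ and $\overline\eps$. The group $\mathrm{Gal}(E_2/E)$ has a central element acting by $-1$ on $\Vb(1)$. So $\xi$ restricts to a non-zero homomorphism on $G_{E_2}$, whose image spans $\Vb(1)$. Since $g-1$ is not invertible on $\Vb(1)$, we can multiply $g$ by an element of $G_{E_2}$ so that $\xi(g) \notin (g-1)\Vb(1)$. This preserves all the conditions modulo $\varpi$.

In both situations we finally multiply $g$ by an element of inertia at $r$. This changes none of the above, and by Lemma \ref{lem:phi} it allows us to ensure (3). We conclude by Chebotarev's theorem.
\end{proof}

Fix an admissible $\q$ and a lift $\Fr_\q \in G_E$. For an eigenvalue $\beta$ as in Definition \ref{def:adm}, let $e_\beta \in \Oc[[G_E]]$ be the projector onto the part where $\Fr_\q-\beta$ is topologically nilpotent. A subscript $\beta$ denotes the image of $e_\beta$. Let $h$ generate the line $H_1$. We apply Lemma \ref{lem:old} with $x_1=q^{N/2}$.

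\begin{prop}\label{pro:ihara}
The image of $Sp_1^*h$ in $H^d(X_0(q),\Vc/\varpi)$ is non-zero.
\end{prop}
\begin{proof}
We use Faltings' comparison theorem \cite[Theorems 5.3 and 6.2]{Fal}; see also \cite{Roz}. It applies at any level prime to $\ell$ once $\ell$ is large in terms of $d$ and the weight. It says that $H^d(-,\Vc/\varpi)$ is Fontaine--Laffaille at $\ell$, that the associated filtered module is logarithmic de Rham cohomology modulo $\varpi$, and that the Hodge spectral sequence degenerates. The comparison is functorial, hence compatible with Hecke correspondences prime to $\ell$.

Suppose that $h$ lies in the kernel of the Galois equivariant map $Sp_2^*$ on $H/\varpi$. This kernel then surjects onto the trivial quotient $\F$, so its Fontaine--Laffaille module has non-zero $\mathrm{Fil}^0$ at the embedding chosen in Section \ref{sec:ext}. For large $\ell$ the corresponding step for $H/\varpi$ is the line spanned by the reduction of $\Ec$. By degeneration, $Sp_2^*\Ec$ vanishes modulo $\varpi$ as a section of $\omega$.

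The form $\Ec'$ is obtained from $\Ec$ by operators which are $\ell$-integral and supported away from $\ell q$. So $Sp_2^*\Ec'$ also vanishes modulo $\varpi$. The special points extend to the integral model, and for large $\ell$ the form $\varphi$ is $\ell$-integral and $\varphi(\Ec'|_{X_{\Gb'}})$ is a unit. Applying $\varphi$ to \eqref{eq:restr} contradicts condition (3) of Definition \ref{def:adm}. Finally $Sp_1^*h$ is a unit multiple of $Sp_2^*h$.
\end{proof}

We now introduce the Taylor--Wiles variable. Let $m \geq 1$, and let $\lambda$ generate $\q^{h_E}$, where $h_E$ is the class number. The extension generated by the $\ell$-th roots of $\lambda/\overline\lambda$ is ramified at $q$. So Chebotarev's theorem gives a split prime $q' \equiv 1 \bmod \ell^m$ at which Frobenius acts by $-1$ on $\Vb$ and $\lambda/\overline\lambda$ is not an $\ell$-th power. Let $\delta:G_E \to \Delta$ be the quotient of order $\ell^m$ of the ring class group of conductor $q'$. The cyclic group $\Delta$ is generated by $\delta(\Fr_\q)$. We put
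\[ \Lambda_m=\Oc[\Delta],\qquad y=\delta(\Fr_\q)-1,\qquad t=q-\alpha(1+y). \]
By purity $t$ is not a zero divisor in $\Lambda_m$, and $\Lambda_m/(t,y)=\Oc/\varpi^k$.

Let $X'$ be the cover of $X$ with parahoric level of type $(n,2)$ at $q'$. The determinant of the block of size $n$ defines a $\Delta$-torsor on $X'$, and hence a local system $\Vc_m=\Vc\otimes\Lambda_m$. As in \cite[\S 5]{Tho} we enlarge $\m$ by the Hecke operators of $\GL_n\times\GL_2$ at $q'$. We require the parameters of the two blocks to be congruent to $(-1,\dots,-1)$ and $(1,1)$.

With coefficients in $\Vc/\varpi$, pull-back and projection identify the localized cohomology of $X$ with that of $X'$. Indeed the Iwahori--Hecke algebra at $q'$ over $\F$ is $\F[\Z^N \rtimes \mathfrak S_N]$, and the two groups are the invariants of $\mathfrak S_N$ and of $\mathfrak S_n\times\mathfrak S_2$ in the cohomology at Iwahori level. Since $-1 \neq 1$, the localization of the latter at the central character is induced from $\mathfrak S_n\times\mathfrak S_2$. The same argument applies with compact supports, with level at $q$, and to Hecke stable subvarieties of the special fibre at $\q$.

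\begin{lemm}\label{lem:Hm}
The complexes $R\Gamma(X',\Vc_m)_\m$ and $R\Gamma_c(X',\Vc_m)_\m$ are free $\Lambda_m$-modules in degree $d$. The first one, denoted $\tilde H$, satisfies $\tilde H/y=H$. It is an extension of $\Lambda_m$ by $V_\Oc\otimes\delta$, and the Hecke algebra acts on it by the eigenvalues of $(V\otimes\delta)\oplus1\oplus\eps$.
\end{lemm}
\begin{proof}
Both complexes are perfect, and their reductions modulo $(\varpi,y)$ are concentrated in degree $d$. This gives freeness, and $\tilde H/y=H$ by Nakayama's lemma. The twist of $\Pi$ by a character of $\Delta$ satisfies Assumption \ref{assu:Pi}, because the character is trivial at every non-split place. By Proposition \ref{pro:ext} each such twist contributes at least $n+1$ dimensions to $\tilde H\otimes\Qlb$. As $\tilde H$ has rank $n+1$ over $\Lambda_m$, there is nothing else.
\end{proof}

\section{Nearby cycles at the level-raising prime}\label{sec:nearby}

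In this section and the next we fix $\q$, $m$ and $q'$. All cohomology has coefficients in $\Vc_m$ and is localized at $\m$, in which we also include the spherical Hecke operators at $q$. By \cite{LS} the cohomology of the generic fibre is that of the nearby cycles, although our models are not proper. Put $\Phi=q^{N/2}\Fr_\q$, which is the Frobenius before the Tate twist.

Let $X_s$ be the special fibre of $X'$ at $\q$, let $X^\circ$ be its ordinary locus and let $Y$ be the complement. The divisor $Y$ is smooth, and it is proper because the cusps are ordinary. We write $R\Gamma_!$ for cohomology with compact support along $Y$ and no condition at the cusps. Put
\[ D=H^{d-1}(Y),\qquad H_!=H^d_!(X^\circ),\qquad H_*=H^d(X^\circ). \]

\begin{lemm}\label{lem:lef}
The module $D$ is free over $\Lambda_m$, of rank bounded independently of $m$ and $q'$. There are exact sequences
\[ 0 \to D \to H_! \to \tilde H \to 0,\qquad 0 \to \tilde H \to H_* \xrightarrow{\ \partial\ } D(-1) \to 0. \]
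\end{lemm}
\begin{proof}
First take coefficients in $\Vc/\varpi$. The complement of $Y$ in the minimal compactification is affine, being the non-vanishing locus of the Hasse invariant. By Artin's theorem $R\Gamma_!(X^\circ)$ lies in degrees $\geq d$. Dually, the cohomology of $X^\circ$ with compact support only at the cusps lies in degrees $\leq d$. The complexes $R\Gamma(X_s)$ and $R\Gamma_c(X_s)$ are concentrated in degree $d$. So the restriction sequence gives $H^i(Y)=0$ for $i<d-1$, and the Gysin sequence gives $H^i(Y)=0$ for $i>d-1$.

With coefficients in $\Vc_m$ the perfect complex $R\Gamma(Y)$ is thus a free module in degree $d-1$, and the two sequences follow. The rank can be computed modulo $(\varpi,y)$ without level at $q'$.
\end{proof}

The model of $X'_0(q)$ classifying isogenies of degree $q$ is strictly semistable \cite{HT02}. Its special fibre is the union of two smooth divisors $Y_0$ and $Y_1$ which meet in a copy of $Y$. On $Y_0$ the isogeny is the Frobenius, and $p_1$ identifies $Y_0$ with $X_s$. On $Y_1^\circ=Y_1\smallsetminus Y$ the isogeny is étale. The computation of nearby cycles in \cite{RZ} gives distinguished triangles
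\begin{gather}
R\Gamma_!(X^\circ) \xrightarrow{\ \ext\ } R\Gamma(X'_0(q)) \longrightarrow R\Gamma(Y_1^\circ) \xrightarrow{+1}, \label{eq:tri1}\\
R\Gamma_!(Y_1^\circ) \longrightarrow R\Gamma(X'_0(q)) \xrightarrow{\ \res\ } R\Gamma(X^\circ) \xrightarrow{+1}. \label{eq:tri2}
\end{gather}
The maps $p_{1*}\circ\ext$ and $\Phi^{-1}\res\circ\, p_2^*$ are the natural maps of Lemma \ref{lem:lef}. Inertia acts through $\Z_\ell(1)$, and for a suitable generator $\tau$, used to identify $D(-1)$ with $D$, we have
\begin{equation}\label{eq:mono}
\tau-1=\ext\circ\,\partial\circ\res \quad\text{on } H^d(X'_0(q)).
\end{equation}

Let $u$ be the projector onto the part where $U \equiv q^{N/2}$. Let $u'$ be the projector onto the part where $q^d/U^t \equiv q^{N/2}\alpha$. Define Galois modules
\[ M=uH^d(X'_0(q)),\qquad M'=u'H^d(X'_0(q)). \]

\begin{lemm}\label{lem:seq}
The maps $\ext:(H_!)_1 \to M_1$ and $\res:M'_\alpha \to (H_*)_\alpha$ are isomorphisms. In particular we have exact sequences of free $\Lambda_m$-modules
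\begin{equation}\label{eq:seq}
0 \to D_1 \to M_1 \xrightarrow{p_{1*}} \tilde H_1 \to 0,\qquad
0 \to \tilde H_\alpha \xrightarrow{u'p_2^*} M'_\alpha \xrightarrow{\tau-1} D_1 \to 0.
\end{equation}
\end{lemm}
\begin{proof}
At infinite level at $q$, the cohomology of the ordinary locus is induced from the parabolic subgroup of $\GL_N(\Q_q)$ which stabilizes the Tate module of the connected part \cite[Chapter IV]{HT01}. This holds with both support conditions, and the maps to and from the cohomology of the Shimura variety are equivariant. The loci $X^\circ$ and $Y_1^\circ$ correspond to the two double cosets at our parahoric level. So the Bernstein centre acts on both triangles. On the outer terms the Hecke polynomial factors as $P(Z)=(Z-\Phi)P^{\text{ét}}(Z)$, where $P^{\text{ét}}$ comes from the étale part.

If a composition of two isogenies of degree $q$ is cyclic and the first one is étale, then so is the second. Hence $U$ acts on \eqref{eq:tri1}. It acts on the first term as $\Phi$, and on the third as $q$ times the analogous operator for the étale part, so that $P^{\text{ét}}(U)=0$ there. Now $P^{\text{ét}}(U)$ is the value at $(U,\Phi)$ of the polynomial $(P(Z)-P(Z'))/(Z-Z')$. It is invertible on the part where $U$ and $\Phi$ are congruent to the same simple root of $P$. So this part of the third term vanishes, and the first map is an isomorphism.

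The transposed argument applies to \eqref{eq:tri2}, where $U^t$ acts on the third term as $q^d\Phi^{-1}$. The sequences then follow from Lemma \ref{lem:lef}, from \eqref{eq:mono} and from $\alpha \equiv q$.
\end{proof}

\begin{lemm}\label{lem:surj}
The map $p_{2*}:M'_\alpha \to \tilde H_\alpha$ is surjective, and it sends $u'p_2^*\tilde H_\alpha$ into $t\tilde H_\alpha$.
\end{lemm}
\begin{proof}
We use the geometry at $\qb$, where $p_2$ and $U^t$ play the roles of $p_1$ and $U$. The first sequence of Lemma \ref{lem:lef} and the map $\ext$ show that $p_{2*}M'$ contains the eigenline of $\Fr_{\qb}$ whose eigenvalue is congruent to $(q\alpha)^{-1}$. This line lies in $V_\Oc\otimes\delta$. The module $p_{2*}M'$ is Galois stable and $\Vb$ is irreducible, so $p_{2*}M'$ contains $V_\Oc\otimes\delta$, and in particular $\tilde H_\alpha$. The second assertion is \eqref{eq:old2} for dual lattices, in which one factor is a unit multiple of $t$.
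\end{proof}

Let $\tilde h \in \tilde H_1$ lift $h$. The vector $up_1^*\tilde h$ is a unit multiple of $Sp_1^*\tilde h$. By Proposition \ref{pro:ihara} it is part of a basis of $M_1$. By \eqref{eq:old2} and admissibility its image under $p_{1*}$ is a unit multiple of $t\tilde h$. So the module
\[ F=M_1/\Lambda_m\,up_1^*\tilde h \]
is free over $\Lambda_m$ and sits in an exact sequence
\begin{equation}\label{eq:F}
0 \longrightarrow D_1 \longrightarrow F \longrightarrow \Lambda_m/t \longrightarrow 0.
\end{equation}
In particular $D_1 \neq 0$. Let $T \subset \mathrm{End}(F)$ be the $\Lambda_m$-algebra generated by the Hecke operators at the good split primes. Let $\p$ be the kernel of the homomorphism $T \to \Lambda_m/t$ given by \eqref{eq:F}.

\begin{prop}\label{pro:new}
The ring $T$ is reduced and $F[1/\ell]$ is free of rank one over $T[1/\ell]$. Each $\Qlb$-point of $T$ comes from a discrete automorphic representation $\pi$ with the following properties.
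\begin{enumerate}
\item The representation $\rho_\pi$ is irreducible, and $\Wc^d(\pi_f) \simeq \rho_\pi$.
\item The operator $\rho_\pi(\tau)-1$ has rank one and maps the line $(\rho_\pi)_\alpha$ onto the line $(\rho_\pi)_1$.
\item Inertia at $q'$ acts by $\delta^{\oplus n}\oplus 1^{\oplus 2}$. Away from $\ell qq'$ the conductor of $\rho_\pi$ is that of $V$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $F[1/\ell]=D_1[1/\ell]$, and by \eqref{eq:seq} it is enough to describe $M'_\alpha[1/\ell]$. As in the proof of Proposition \ref{pro:ext}, the group $G_E$ acts on the localized boundary cohomology by characters congruent to $1$ or $\eps$. So $M'_\alpha[1/\ell]$ lies in intersection cohomology and decomposes according to (B).

Let $\pi$ contribute to it. If $\pi_q$ is unramified then $\pi$ contributes to $\tilde H$. The image of $u'$ in $\pi_q$ is then at most a line, so these representations account exactly for $u'p_2^*\tilde H_\alpha[1/\ell]$.

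Suppose that $\pi_q$ is ramified. Since it has fixed vectors at our parahoric level, its standard module is induced from a twist of the Steinberg representation of $\GL_2$ and from unramified characters. The fixed vectors of this standard module form a line. On this line $q^d/U^t$ acts by the eigenvalue of $\Phi$ on the source of the monodromy operator. This gives (2). By conjugate self-duality, the monodromy at $\qb$ links $\eps$ to $\Vb$. The reduction of $\rho_\pi$ is $\Vb\oplus1\oplus\overline\eps$, so the constituent of $\rho_\pi$ whose reduction contains $\Vb$ is all of $\rho_\pi$.

The parameter of $\pi$ is therefore cuspidal. So $\pi$ is tempered, it has multiplicity one, and $\dim\Wc^d(\pi_f)=N$. As $\rho_\pi$ has distinct Hodge--Tate weights, it is induced from a subgroup of index at most $N$, the inducing representation being irreducible on every open subgroup. For large $\ell$ the representation $\Vb$ remains irreducible on subgroups of index at most $N!$, and it occurs only once in the reduction. So the index is $1$. An irreducible semisimple Lie algebra containing a nilpotent element of rank one is $\mathfrak{sl}_N$ or $\mathfrak{sp}_N$ \cite[Chapter 1]{Kat}. Lemma \ref{lem:ident} now gives (1).

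At $q'$ the two blocks have parameters congruent to $-1$ and to $1$, so they are not linked. Hence $\pi_{q'}$ is irreducibly induced from a spherical representation of $\GL_n\times\GL_2$, twisted by $\delta$ on the first factor. Its localized space of vectors of our type is a line. Away from $\ell qq'$ the conductor of $\rho_\pi$ is at most that of $V$, by the choice of $K$, and at least that of $\Vb$. Assumption \ref{assu:ell} gives (3). Thus $\pi$ contributes one line to $M'_\alpha\otimes\Qlb$, and $\pi_f$ is determined by $\rho_\pi$. This proves the first assertion.
\end{proof}

\section{The Eisenstein ideal and Selmer groups}\label{sec:ideal}

Let $\rho=\prod_\pi\rho_\pi$, where $\pi$ runs over the points of $T$, and let $R$ be the $T$-algebra generated by $\rho(G_E)$. The trace of $\rho$ takes values in $T$ and is residually multiplicity free. By \cite[Theorem 1.4.4]{BC} the ring $R$ is a generalized matrix algebra for the idempotents $e_1$, $e_\eps=e_{q^{-1}}$ and $e_V=1-e_1-e_\eps$. We have $e_VRe_V \simeq M_n(T)$. For $\beta,\gamma \in \{\alpha,1,\eps\}$ put $R_{\beta\gamma}=e_\beta Re_\gamma$, so that $R_{\beta\beta}=T$. Let $I$ be the sum of the ideals $R_{\beta\gamma}R_{\gamma\beta}$ with $\beta \neq \gamma$. We have $I \subset \p$.

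For a proper ideal $\mathfrak b \supset I$, the diagonal blocks define representations $\rho_\alpha$, $\rho_1$, $\rho_\eps$ over $T/\mathfrak b$ which lift $\Vb$, $1$, $\overline\eps$. If $\{\beta,\gamma,\zeta\}=\{\alpha,1,\eps\}$ then \cite[Theorem 1.5.5]{BC} gives an injection
\begin{equation}\label{eq:BC}
\mathrm{Hom}_T(R_{\beta\gamma}/R_{\beta\zeta}R_{\zeta\gamma},\,T/\mathfrak b) \longrightarrow \mathrm{Ext}^1_{G_E}(\rho_\gamma,\rho_\beta),
\end{equation}
whose image consists of $R$-modules. An $R$-module of finite length is a quotient of a lattice in a sum of copies of the $\rho_\pi$. So it is Fontaine--Laffaille at $\ell$, and it is unramified wherever $\rho$ is. We recall that for large $\ell$ the Fontaine--Laffaille classes are the reductions of the integral classes in $H^1_f$ \cite[\S 4]{BK}. We put
\[ B=R_{\alpha1},\qquad C=R_{1\alpha},\qquad \nu=\rho(\tau)-1 \in C. \]

\begin{lemm}\label{lem:inertia}
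An $R$-module killed by $e_V$ is unramified at every place $v \nmid \ell$.
\end{lemm}
\begin{proof}
The quotient of $R$ by its radical is $\F\times M_n(\F)\times\F$. An idempotent whose image lies in the middle factor belongs to $Re_VR$. So it is enough to show that $\rho(g)-1$ is a multiple of such an idempotent for $g$ in the inertia group $I_v$. Above $q$ and $q'$ this follows from Proposition \ref{pro:new}, using the projectors attached to Frobenius.

Let $v$ be another place, and let $s$ be the codimension of $\Vb^{I_v}$ in $\Vb$. The representations $\rho_\pi$ and $\Vb$ have the same conductor and the same Swan conductor. So $\rho_\pi^{I_v}$ has codimension $s$ for every $\pi$. The left ideal of $R$ generated by the elements $\rho(g)-1$ contains an idempotent $e$ lifting an idempotent of rank $s$ in $M_n(\F)$. On each $\rho_\pi$ the kernel of $e$ contains $\rho_\pi^{I_v}$ and has the same dimension. Hence $\rho(g)-1=(\rho(g)-1)e$.
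\end{proof}

\begin{lemm}\label{lem:I}
We have $R_{\eps1}=R_{\eps\alpha}B$, $R_{1\eps}=CR_{\alpha\eps}$ and $I=CB$.
\end{lemm}
\begin{proof}
By \eqref{eq:BC} and Lemma \ref{lem:inertia}, we need to show that $H^1(E,\F(1))$ and $H^1(E,\F(-1))$ contain no non-zero class which is Fontaine--Laffaille at $\ell$ and unramified elsewhere. For $\F(1)$ this is Kummer theory, since $\ell$ divides neither $h_E$ nor the order of $\Oc_E^\times$. For $\F(-1)$ such a class is locally trivial at $\ell$, by the connected-étale sequence. By Poitou--Tate duality the group of these classes is dual to a subgroup of $H^2(\Oc_E[1/\ell],\F(2))=K_2(\Oc_E)\otimes\F$. It vanishes for large $\ell$ because $K_2(\Oc_E)$ is finite.

It follows that $I=CB+R_{\eps\alpha}R_{\alpha\eps}$. Conjugate self-duality defines a $T$-linear anti-involution of $R$ which preserves the trace and exchanges the residual constituents $1$ and $\overline\eps$. The ideals $R_{\beta\gamma}R_{\gamma\beta}$ do not depend on the lifts of the residual idempotents. So the two summands of $I$ are equal.
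\end{proof}

\begin{lemm}\label{lem:C}
The $T$-module $C$ is generated by $\nu$.
\end{lemm}
\begin{proof}
We first show that $\nu \notin \m C$. Let $g \in \Oc[[G_E]]$. Since $V_\Oc\otimes\delta$ is a submodule of $\tilde H$, we have $e_1g\tilde H_\alpha=0$. So the map $ue_1g:M'_\alpha \to M_1$ kills $u'p_2^*\tilde H_\alpha$ and takes values in the kernel of $p_{1*}$. By \eqref{eq:seq} it induces an endomorphism of $D_1$. By Proposition \ref{pro:new} (1) this construction factors through a $T$-linear map $C \to \mathrm{End}_T(D_1)$, which sends $\nu$ to the identity. As $D_1 \neq 0$, the claim follows from Nakayama's lemma.

We have $R_{1\eps}R_{\eps\alpha} \subset \m C$ by Lemma \ref{lem:I}. So \eqref{eq:BC} embeds the dual of $C/\m C$ in $H^1(E,\Vb^\vee)$. The classes obtained in this way are unramified outside $\ell\q$. Indeed at each other place $v$ where $\rho$ ramifies we have $H^0(E_v,\Vb(1))=0$, so that every local class is unramified. At $\qb$ and above $q'$ this vanishing follows from the choice of Frobenius. At a place where $\Pi$ ramifies, the eigenvalues of Frobenius on $\Vb(1)^{I_v}$ are the reductions of those on $V(1)^{I_v}$, by Assumption \ref{assu:ell}. These are fixed algebraic numbers, different from $1$ by purity, and $\ell$ is large.

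Let $\mathrm{Sel}$ denote the group of classes which are Fontaine--Laffaille at $\ell$ and unramified elsewhere. Since $\nu \notin \m C$, one of our classes is ramified at $\q$. The singular quotient of $H^1(E_\q,\Vb^\vee)$ is a line, dual to the unramified cohomology of $\Vb(1)$. By global reciprocity every element of $\mathrm{Sel}(\Vb(1))$ vanishes at $\q$. This holds for every admissible place, so $\mathrm{Sel}(\Vb(1))=0$ by Lemma \ref{lem:cheb}.

In the Greenberg--Wiles formula for $\Vb^\vee$ the places above $\ell$ contribute $n$, the number of negative Hodge jumps, and the complex place contributes $-n$. Hence $\mathrm{Sel}(\Vb^\vee)=0$. The dual of $C/\m C$ thus embeds in the singular quotient at $\q$, and $C$ is cyclic.
\end{proof}

\begin{prop}\label{pro:bound}
Assume that $\dim H^1_f(E,V) \leq 1$. There is an integer $a$, independent of $\q$, $m$ and $q'$, with the following property. If $\q$ has precision $k>a$, there is $b \in e_\alpha\Oc[[G_E]]e_1$ such that $z=\tr(\nu\rho(b))$ lies in $\p$ and $\p/(z,\p^2)$ has length at most $a$.
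\end{prop}
\begin{proof}
Put $\mathfrak b=(\p,y)$, so that $T/\mathfrak b=\Oc/\varpi^k$. Let $\mathcal S \subset H^1(E,V_\Oc\otimes\Q_\ell/\Z_\ell)$ be the Selmer group with the Bloch--Kato condition at $\ell$, no condition where $\Pi$ ramifies, and the unramified condition elsewhere. It is cofinitely generated, of corank $\dim H^1_f(E,V)$.

By Lemma \ref{lem:I} we have $R_{\alpha\eps}R_{\eps1} \subset IB$. So \eqref{eq:BC} embeds the dual of $B/\mathfrak bB$ in $H^1(E,V_\Oc/\varpi^k)$. The resulting classes are unramified above $q$ and $q'$, since $\Vb^\vee(1)$ has no Frobenius eigenvalue $1$ there. As $H^0(E,\Vb)=0$, they inject into $\mathcal S$. Thus $B/\mathfrak bB$ is a quotient of the Pontryagin dual of $\mathcal S$, which has rank at most one. Let $a_1$ be the length of its torsion submodule. We can choose $b$ so that $B/(\mathfrak bB+T\rho(b))$ has length at most $a_1$. By Lemmas \ref{lem:I} and \ref{lem:C} we have $I=\nu B$, so $I/(z,\mathfrak bI)$ has length at most $a_1$.

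Next consider $T/I$. The characters $\rho_1$ and $\rho_\eps\eps^{-1}$ are unramified everywhere, by Lemma \ref{lem:inertia} and the Fontaine--Laffaille condition. They are trivial because $\ell \nmid h_E$. The representation $\rho_\alpha\otimes\delta^{-1}$ is conjugate self-dual, Fontaine--Laffaille at $\ell$, and unramified away from $\ell$ and the ramification of $\Pi$. Let $R_V$ be the universal ring for such deformations of $\Vb$, and let $\mathfrak a$ be the ideal of the point $V_\Oc$. Since $T$ is generated by traces, $T/I$ is a quotient of $R_V\otimes_\Oc\Lambda_m$. So $\p/I$ is generated by $\mathfrak a$ and $t$.

By Proposition \ref{pro:new} (2), the eigenvalues of $\rho(\Fr_\q)$ on $e_\alpha$ and $e_1$ have ratio $q$ in $T$. Modulo $(I,\mathfrak a)$ they are $\alpha(1+y)$ and $1$. Hence $t \in (I,\mathfrak a)$, and $\p/I$ is generated by $\mathfrak a$ alone.

The image of $G_{E(\mu_{\ell^\infty})}$ contains $\Sb(\Oc_0)$, so it is enormous in the sense of \cite{NT}. By \cite[Theorem 1]{NT} we have $H^1_f(\Q,\mathrm{ad}\,V)=0$. The local conditions away from $\ell$ are automatic because $\Pi$ is generic, so this group is the tangent space of $R_V[1/\ell]$ at $V$. Therefore $\mathfrak a/\mathfrak a^2$ has finite length $a_2$.

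Altogether $\p/(z,\mathfrak b\p)$ has length at most $a=a_1+a_2$. This module is the quotient of $\p/(z,\p^2)$ by $y$, which acts on it as a unit times $\varpi^k$. If $k>a$ the two modules are equal.
\end{proof}

\section{Patching in one variable}\label{sec:patch}

If $T$ were a discrete valuation ring with $\p=(z)$, multiplicity one and \eqref{eq:F} would give $D_1=zF$. The following lemma is a substitute for this equality. Let $\Lambda=\Oc[[y]]$, with maximal ideal $\n$. We view $\Lambda_m$ as a quotient of $\Lambda$, and $t=q-\alpha(1+y)$ as an element of $\Lambda$.

\begin{lemm}\label{lem:patch}
Suppose given, for each $m \geq 1$,
\begin{itemize}
\item a finite local $\Lambda_m$-algebra $T_m$, an ideal $\p_m$ with $T_m/\p_m=\Lambda_m/t$, and an element $z_m \in \p_m$ such that $\p_m/(z_m,\p_m^2)$ has length at most $a$;
\item a faithful $T_m$-module $F_m$, free of bounded rank over $\Lambda_m$, with $F_m[1/\ell] \simeq T_m[1/\ell]$;
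\item a submodule $F'_m \subset F_m$ with $F_m/F'_m \simeq T_m/\p_m$.
\end{itemize}
Then for infinitely many $m$ we have $\varpi^aF'_m \subset z_mF_m+(\p_m,y)F'_m$.
\end{lemm}
\begin{proof}
The ideal $\p_m$ is generated by $z_m$ and $a$ further elements. So $T_m$ is a quotient of $\Lambda[X_0,\dots,X_a]$ with $X_0 \mapsto z_m$. By the Cayley--Hamilton theorem on $F_m$, the number of generators of $T_m$ as a $\Lambda$-module is bounded. For each $j$ the data modulo $\n^j$ therefore fall into finitely many isomorphism classes. A diagonal argument gives a finite local $\Lambda$-algebra $T$, an ideal $\p$ with $T/\p=\Lambda/t$, an element $z \in \p$, a $T$-module $F$ which is free over $\Lambda$, and a submodule $F'$ with $F/F' \simeq T/\p$. For each $j$ these agree modulo $\n^j$ with the data at infinitely many levels $m$. The length of $\p/(z,\p^2)$ is at most $a$.

We first record what remains of multiplicity one. Let a variable $Z$ act through an element $\theta \in \Lambda[X_0,\dots,X_a]$. The characteristic polynomial of $\theta$ on $F_m$ divides every element of the Fitting ideal of $T_m$ over $\Lambda_m[Z]$. Indeed this holds after inverting $\ell$, and the polynomial is monic. Fitting ideals commute with base change, so the divisibility passes to the limit. Over $\mathcal K=\mathrm{Frac}\,\Lambda$ it says that
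\begin{equation}\label{eq:div}
\det(Z-\theta \mid F\otimes\mathcal K) \quad\text{divides}\quad \det(Z-\theta \mid T\otimes\mathcal K) \qquad\text{for all }\theta \in T.
\end{equation}

Choose $z'=z+\mu t^2$ with $\mu \in \Oc$, such that $z'$ is injective on $F$. We have $(z',\p^2)=(z,\p^2)$. So the Fitting ideal of $\p/z'T$ over $T$ contains an element $s \equiv \varpi^a \bmod \p$, and $s\p \subset z'T$. The maximal ideal of the localization $T_\p$ is thus generated by $z'$. This element is not nilpotent, as it acts injectively on $F_\p \neq 0$. Hence $T_\p$ is a discrete valuation ring and $F_\p$ is free over it. The fraction field of $T_\p$ is a factor of $T\otimes\mathcal K$. Applying \eqref{eq:div} to a multiple of the corresponding idempotent shows that $F_\p$ has rank one. So $F'_\p=z'F_\p$.

We claim that $sF' \subset z'F$. Since $z'F$ is free over $\Lambda$, this can be checked at the primes of $T$ lying over primes of height one of $\Lambda$. At $\p$ we have just proved it. The other such primes do not contain $\p$, and at those $s$ is a multiple of $z'$. Using $tF \subset F'$ we obtain
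\[ \varpi^aF' \subset zF+\p F'. \]

Take $j>k$ and a level $m$ at which the data agree modulo $\n^j$. Then
\[ \varpi^aF'_m \subset z_mF_m+\p_mF'_m+(F'_m\cap\n^jF_m). \]
The module $F'_m$ is obtained from $F_m$ by multiplying one basis vector by $t \notin \n^2$. So the last term lies in $\n^{j-1}F'_m \subset (t,y)F'_m$.
\end{proof}

\section{A converse theorem}\label{sec:main}

\begin{theo}\label{thm:main}
Let $E$ be an imaginary quadratic field and $n \geq 2$ an even integer. Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_n(\A_E)$ satisfying Assumption \ref{assu:Pi}. There is an integer $\ell_0$ such that the following holds for every $\ell>\ell_0$ and every $\iota$ for which $V$ satisfies Assumption \ref{assu:ell}. If
\[ \dim H^1_f(E,V) \leq 1, \]
then the Eisenstein extension \eqref{eq:intro} does not split. More precisely, the class of $H$ in $H^1(E,V_\Oc)$ is not divisible by $\varpi^{a+1}$, where $a$ is the integer of Proposition \ref{pro:bound}.
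\end{theo}
\begin{proof}
By Lemma \ref{lem:cheb} we can fix an admissible place $\q$ of precision $k>a$. For each $m$ choose a prime $q'$ as in Section \ref{sec:aux}, and then $b$ and $z$ as in Proposition \ref{pro:bound}. Lemma \ref{lem:lef}, the sequence \eqref{eq:F} and Proposition \ref{pro:new} show that the data $(T,\p,z,F,D_1)$ satisfy the hypotheses of Lemma \ref{lem:patch}. So we can fix $m$ such that
\[ \varpi^aD_1 \subset zF+(\p,y)D_1. \]

By \eqref{eq:mono} the operator $(\tau-1)b$ maps $M_1$ to $D_1$. It equals $(\tau-1)u'b$, because $u'$ acts as the identity on $(H_*)_\alpha$. It kills $up_1^*\tilde h$, because $\tilde H$ is unramified at $\q$. On the line $(\rho_\pi)_1$ it acts by its trace, which is $z$. So it induces multiplication by $z$ on $F$, and $zF=(\tau-1)u'bM_1$. The second sequence in \eqref{eq:seq} now gives
\[ \varpi^aM'_\alpha \subset u'bM_1+u'p_2^*\tilde H_\alpha+(\p,y)M'_\alpha, \]
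where $\p$ stands for its preimage in the abstract Hecke algebra.

We apply $p_{2*}$ and use Lemma \ref{lem:surj}. The map $p_{2*}u'$ is Galois equivariant, so it sends $bM_1$ into $b\tilde H_1$. The ideal $\p$ acts on $\tilde H$ by multiples of $t$. Reducing modulo $y$ we find
\[ \varpi^aH_\alpha \subset \Oc\,bh+\varpi^kH_\alpha. \]
Since $k>a$, the vector $bh$ is not divisible by $\varpi^{a+1}$.

If $H/\varpi^{a+1}$ were split, its invariant line would be the eigenline of $\Fr_\q$ spanned by $h$. This line is killed by $b \in e_\alpha\Oc[[G_E]]$, a contradiction. The same argument shows that $H[1/\ell]$ does not split.
\end{proof}

\begin{coro}
Let $\Pi$, $\ell$ and $\iota$ be as in Theorem \ref{thm:main}. Either $\dim H^1_f(E,V) \geq 2$, or $H^1_f(E,V)$ is a line spanned by the Abel--Jacobi class of the cycle of Proposition \ref{pro:cycle}. In the second case this cycle is not algebraically equivalent to zero.
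\end{coro}
\begin{proof}
Only the last assertion remains to be proved. Over a finite extension of $E$, the class of an algebraically trivial cycle comes from the Tate module of an abelian variety. Such a Tate module has no non-zero map to $V$, whose Hodge jumps are different from $0$ and $-1$.
\end{proof}

\begin{rema}
For $n=2$ one may take the base change of a non-CM newform of weight $2s$ and trivial character, twisted by an anticyclotomic character of infinity type $(z/\overline z)^j$ with $j \geq s+1$. Assumption \ref{assu:Pi} holds if the character ramifies only at split primes, the level is prime to the discriminant of $E$, and the inert part of the level is a product of an odd number of distinct primes. By the large image theorems of Ribet and Momose and by level lowering, Assumption \ref{assu:ell} then holds at almost all primes of degree one of the field of coefficients.
\end{rema}

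\begin{rema}
We do not prove the opposite implication, that $\kappa \neq 0$ forces the Selmer group to have dimension one, and we do not relate $\kappa$ to $L'(1/2,\Pi)$. The extension \eqref{eq:intro} exists as soon as $|a_i| \geq 3/2$ for all $i$. We need the $a_i$ to have the same sign mainly for Proposition \ref{pro:ihara}, where this makes the Eisenstein class holomorphic. We do not know how to prove that proposition without this condition.
\end{rema}

\end{document}
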